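\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Square summable eigenfunction bounds]{Square summable $L^p$ eigenfunction bounds for Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weighted $L^p$ bounds for quasimodes and spectral clusters of $-\Delta+V$ in $\R^n$, $n\ge2$, assuming only that $V$ has bounded second derivatives. For every $p>2$ the bounds are square summable over the dyadic regions in which Koch and Tataru obtained a uniform estimate. This proves a stronger form of their conjecture for all such potentials, and the method also removes the logarithm from the turning point estimate of Koch, Tataru and Zworski. We show that the weights in the classically allowed region and the summation exponent are optimal.
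\end{abstract}

\maketitle

\section{Introduction}

On a compact manifold the sharp $L^p$ bounds for spectral clusters of the Laplacian are due to Sogge \cite{Sogge}. For a Schr\"odinger operator $H_V=-\Delta+V$ at energy $E$ there is an additional source of concentration, since classical particles slow down near the surface $\{V=E\}$. The model case is the Hermite operator $H=-\Delta+x^2$ in $\R^n$, which was studied by Karadzhov \cite{Kar} and Thangavelu \cite{Th}.

Koch and Tataru \cite{KT} divided the allowed region dyadically according to the distance to this surface, and found the sharp $L^p$ bound in each piece. Their result holds for $H$ and for all $C^2$ potentials which resemble $x^2$. It controls the supremum over the pieces, and they conjectured in \cite[Remark 3.1]{KT} that for $p>2$ the weighted $L^p$ norm over the whole space obeys the same bound. The difference is most visible at the exponent
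\[
p_e=\frac{2(n+3)}{n+1},
\]
where all the pieces have the same weight and adding them up costs a logarithm. The same logarithm appears in the estimate of Koch, Tataru and Zworski \cite[Theorem 2]{KTZ} for quasimodes of $-h^2\Delta_g+V$, and they left open whether it is needed.

For exact eigenfunctions of the Hermite operator more is known. Jeong, Lee and Ryu \cite{JLR} proved the $L^{p_e}$ bound and the conjectured weighted bounds when $n\geq 3$. They discovered that the interaction between two dyadic pieces decays with the ratio of their scales. (By Schur's test, their estimate also implies square summability of the $L^p$ norms in that setting.) The $L^{10/3}$ bound for $n=2$ was obtained in 2026 by the same authors \cite{JLR2} and independently by Xie and Zhang \cite{XZ}. These results are specific to the potential $x^2$. The proof in \cite{JLR} starts from Mehler's formula, and the one in \cite{XZ} from separation of variables.

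In this article we treat all potentials with bounded second derivatives, all $n\ge2$ and all $p>2$. No growth or sign condition is imposed on $V$, and the surface $\{V=E\}$ may be singular. The supremum over the dyadic pieces is replaced by an $l^2$ sum, and $L^p$ by the Lorentz space $L^{p,2}$.

As in \cite{JLR}, the goal is decay for the interaction of different scales. The kernel of the spectral projector has caustics, and we avoid them by first restricting the velocity to a narrow cone, the same one at all scales. The separate treatment of non-glancing modes in \cite{XZ} is related to this. In Section 2 we show that the restricted kernel satisfies a dispersive estimate which is uniform in the two speeds involved. The only input is the phase space localization of the Schr\"odinger flow from \cite{KT2,Tat}.

Section 3 contains the main result, Theorem~\ref{main}. In Section 4 we extend the endpoint bound to $C^{1,1}$ metrics and to general semiclassical symbols, which answers the question in \cite{KTZ}. In the last section we discuss sharpness.

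We close the introduction with the case $p=p_e$ of the main result. If $n\ge2$ and $|\pa^2V|\lesssim1$ then, uniformly in $E\in\R$,
\begin{equation}\label{special}
\big\|(1+|V-E|^{\frac12}+|\nabla V|)^{\frac1{n+3}}\phi\big\|_{L^{p_e,2}(\R^n)}
\lesssim\|\phi\|_{L^2}+\|(H_V-E)\phi\|_{L^2}.
\end{equation}
Recall that $L^{p_e,2}$ is strictly contained in $L^{p_e}$. The index $2$ cannot be lowered, even for Hermite eigenfunctions.

\section{Dispersive estimates in a fixed direction}

Let $a(x,\xi)$ be a smooth real symbol on $\R^{2n}$ with
\begin{equation}\label{a1}
|\pa^\alpha_{x,\xi} a|\le c_\alpha\quad(|\alpha|\ge2),\qquad \pa_\xi^2a\ge c_0I,\quad c_0>0 .
\end{equation}
Its Weyl quantization $A=a^w$ is essentially selfadjoint on the Schwartz space $\mathcal S$, and $e^{-itA}$ preserves $\mathcal S$. We denote the velocity by
\[
v(x,\xi)=\pa_\xi a(x,\xi).
\]
For fixed $x$ this is a bilipschitz function of $\xi$. In order to rescale we also assume that, for a parameter $\la\ge1$,
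\begin{equation}\label{a2}
|\pa_x^\alpha\pa_\xi^\beta a|\le c_{\alpha\beta}(\la+|v|)^{2-|\beta|-\min(|\alpha|,2)},\qquad|\alpha|+|\beta|\ge2 .
\end{equation}
All estimates are uniform in $\la$. The main example is $a=\xi^2+V(x)$, where the derivatives of $V$ of order at least two are bounded. It satisfies \eqref{a2} for every $\la$.

We write $\Op(b)=b(x,D)$ for the left quantization and $\{a,b\}=a_\xi\cdot b_x-a_x\cdot b_\xi$. For an order function $M$, the class $S(M)$ consists of the symbols which are $O(M)$ together with all their derivatives. We use the following facts from the calculus in \cite[Chapter 4]{Z}, with Taylor's formula for the remainders.

\begin{itemize}
\item Symbols in $S(1)$ give $L^2$ bounded operators.
\item Suppose $\pa_\xi^kb\in S(M_1)$ and $\pa_x^kc\in S(M_2)$. Modulo $S(M_1M_2)$, the symbol of $\Op(b)\Op(c)$ is $bc$ if $k=1$, and $bc-ib_\xi\cdot c_x$ if $k=2$.
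\item If $\pa_x\pa_\xi b\in S(M)$ then $b^w-\Op(b)$ and $\Op(b)^*-\Op(\bar b)$ belong to $\Op S(M)$. In particular $A-\Op(a)\in\Op S(1)$.
\end{itemize}
For $\nu\gtrsim1$ we say that $b\in S_\nu$ if $|\pa_x^\alpha\pa_\xi^\beta b|\lesssim\nu^{-|\beta|}$ for all $\alpha,\beta$. This is the usual semiclassical class with $h=\nu^{-1}$.

Let $t_0\le 1$ be the small constant in Lemma~\ref{flow} below, and let $I=\{t_0/4\le|t|\le t_0\}$. For $0<T\le1$ we denote by $\Pi_T$ any operator of the form
\[
\Pi_T=\int\psi(t/T)e^{-itA}\,dt ,
\]
where $\psi$ is supported in $I$ and belongs to a fixed bounded set of $C^\infty$.

\begin{theorem}\label{disp}
Let $a$ satisfy \eqref{a1} and \eqref{a2}. There is $\e>0$ with the following property. Let $1\lesssim\nu\le\mu\lesssim\la$, and let $\omega\in\R^n$ with $\frac12\le|\omega|\le2$. Let $b_\mu\in S_\mu$ and $b_\nu\in S_\nu$ be real symbols supported in $\{|v-\mu\omega|\le\e\mu\}$ and $\{|v-\nu\omega|\le\e\nu\}$, respectively. Then
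\begin{equation}\label{dispest}
\|\Op(b_\mu)\Pi_T\Op(b_\nu)^*\|_{L^1\to L^\infty}\lesssim T^{-\frac{n-1}2}(\mu\nu)^{-\frac12}.
\end{equation}
\end{theorem}

The common direction $\omega$ enters as follows. If a trajectory joins two given points in time $t$, then its energy changes with $t$ at a rate which is roughly $t^{-1}$ times the inner product of the initial and final velocities. Caustics occur where this rate vanishes. Under our hypothesis it has size $\mu\nu/T$.

Let $\Phi^t=(x^t,\xi^t)$ be the Hamilton flow of $a$. Let $\varphi_z$ be the $L^2$ normalized Gaussian wave packet of unit width centered at $z\in\R^{2n}$, so that $f=(2\pi)^{-n}\int\langle f,\varphi_z\rangle\varphi_z\,dz$. We use the following result of \cite{KT2,Tat}, in the form stated in \cite[Theorem 1]{MMT}.

\begin{lemma}\label{packets}
If $a$ satisfies \eqref{a1} and $|t|\le1$, then $\Phi^t$ is bilipschitz and
\[
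|\langle e^{-itA}\varphi_z,\varphi_{z'}\rangle|\lesssim_N\langle z'-\Phi^tz\rangle^{-N}\qquad\text{for all }N .
\]
\end{lemma}

\begin{lemma}\label{flow}
Let $a$ satisfy \eqref{a1}. There is $t_0>0$, depending only on $c_0$ and $\|\nabla^2a\|_{L^\infty}$, such that for $0<|t|\le t_0$
\begin{equation}\label{force}
|\nabla a(\Phi^tz)|\sim|\nabla a(z)|\lesssim|t|^{-1}\big(|v(z)|+|v(\Phi^tz)|\big).
\end{equation}
In addition, the matrix $t^{-1}\pa_\eta x^t(y,\eta)$ is bounded and its symmetric part is at least $c_0/2$.
\end{lemma}

\begin{proof}
Along the flow we have $\frac d{dt}\nabla a=O(|\nabla a|)$, which gives the first relation. Since $\dot v=a_{\xi x}v-a_{\xi\xi}a_x$, it also gives
\[
v(\Phi^tz)-v(z)=-\Big(\int_0^ta_{\xi\xi}(\Phi^sz)\,ds\Big)a_x(z)+O\big(|t||v(z)|+t^2|\nabla a(z)|\big).
\]
This implies the second relation for small $t$. The linearized flow yields $\pa_\eta x^t=\int_0^ta_{\xi\xi}\,ds+O(t^2)$, which proves the last assertion.
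\end{proof}

Thus for $t\in I$ the map $\eta\mapsto t^{-1}x^t(y,\eta)$ is Lipschitz and strongly monotone, hence a bilipschitz bijection of $\R^n$. Given $x,y\in\R^n$ we can therefore define $\xi(t)$ and $\eta(t)$ by
\[
\Phi^t(y,\eta(t))=(x,\xi(t)),\qquad t\in I .
\]
For a compact set $\Gamma\subset\R^n$ and a function $g$ on $\R^n$ we write $g=O_\Gamma(1)$ if
\[
|\pa^\alpha g(\eta)|\lesssim_{\alpha,N}\langle\dist(\eta,\Gamma)\rangle^{-N}\qquad\text{for all }\alpha,N .
\]
The next lemma contains what can be said without using the oscillation in time.

\begin{lemma}\label{nonosc}
Let $a$ satisfy \eqref{a1}, let $f=O_{\Gamma_1}(1)$ and $g=O_\Gamma(1)$, and set
\[
u(t)=\langle e^{-itA}g(D)\delta_y,f(D)\delta_x\rangle,\qquad d(t)=\dist(\xi(t),\Gamma_1)+\dist(\eta(t),\Gamma).
\]

a) For $t\in I$ and all $N$ we have $|u(t)|\lesssim\langle d(t)\rangle^{-N}$.

b) Let $\mu,\rho\ge1$ and $\frac12\le|\omega|\le2$, and let $\e$ be small, depending only on $c_0$ and $\|\nabla^2a\|_{L^\infty}$. Assume that $|v-\mu\omega|\le\e\mu$ on $\{x\}\times\Gamma_1$, that $|v|\lesssim\mu$ on $\{y\}\times\Gamma$, and that
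\begin{equation}\label{flat}
|\omega\cdot(\eta-\eta')|\le\e^{\frac12}|\eta-\eta'|+O(\rho),\qquad\eta,\eta'\in\Gamma .
\end{equation}
Then $\int_I|u(t)|\,dt\lesssim\rho/\mu$.
\end{lemma}

\begin{proof}
a) Integration by parts in the frequency variable gives
\[
|\langle g(D)\delta_y,\varphi_z\rangle|\lesssim\langle\dist(z,\{y\}\times\Gamma)\rangle^{-N},
\]
and similarly for $f$. We expand both functions in wave packets and use Lemma~\ref{packets} to get
\[
|u(t)|\lesssim\int\langle s(z)\rangle^{-N}dz,\qquad s(z)=\dist(z,\{y\}\times\Gamma)+\dist(\Phi^tz,\{x\}\times\Gamma_1).
\]
Put $z_t=(y,\eta(t))$. For $z=(y',\eta')$, Lemma~\ref{flow} shows that
\[
|z-z_t|\lesssim|y'-y|+|x^t(z)-x|\le s(z).
\]
As $s$ is Lipschitz, we also have $d(t)=s(z_t)\lesssim s(z)$. Hence the integrand is bounded by a multiple of $\langle z-z_t\rangle^{-N/2}\langle d(t)\rangle^{-N/2}$.

b) By part (a) it is enough to show that for $r\ge1$ the set $J_r=\{t\in I:d(t)\le r\}$ has measure $O((\rho+r)/\mu)$. This is clear if $r\ge\e\mu$. Otherwise take $t,t'\in J_r$ with $|t-t'|\le c$, where $c$ is a small constant. The trajectory which starts at $(y,\eta(t'))$ has velocity $O(\mu)$ at time $0$, and velocity $\mu(\omega+O(\e))$ at time $t'$. By \eqref{force} we have $|\nabla a|\lesssim\mu$ along it. If $c$ is small enough then its velocity remains $\mu(\omega+O(\e))$ between $t$ and $t'$. Therefore
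\[
x^t(y,\eta(t))-x^t(y,\eta(t'))=x^{t'}(y,\eta(t'))-x^t(y,\eta(t'))=(t'-t)\mu(\omega+O(\e)).
\]
Since $t^{-1}x^t(y,\cdot)$ is Lipschitz and strongly monotone, for small $\e$ this implies
\[
|\omega\cdot(\eta(t)-\eta(t'))|\ge c_1|\eta(t)-\eta(t')|\sim\mu|t-t'|,
\]
with $c_1>0$ independent of $\e$. Both $\eta(t)$ and $\eta(t')$ are within distance $r$ of $\Gamma$. If $\e^{1/2}\le c_1/2$ then \eqref{flat} gives $\mu|t-t'|\lesssim\rho+r$. We conclude by covering $I$ with $O(1)$ intervals of length $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disp}]
By the Cauchy--Schwarz inequality, $\|\Op(b_\mu)\|_{L^2\to L^\infty}\lesssim\mu^{n/2}$. So the left side of \eqref{dispest} is $O(T(\mu\nu)^{n/2})$, which suffices if $T\mu\nu\le1$.

Otherwise $T\gtrsim\la^{-2}$, and by \eqref{a2} the symbol $Ta(T^{1/2}x,T^{-1/2}\xi)$ satisfies \eqref{a1} uniformly. The constant $c_0$ and the bound on the second derivatives are preserved. This rescaling replaces $T,\mu,\nu$ by $1,T^{1/2}\mu,T^{1/2}\nu$, and the original kernel is $T^{1-n/2}$ times the new one. Hence we may assume that $T=1$, that $a$ satisfies \eqref{a1}, and that
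\[
\nu\le\mu,\qquad R:=(\mu\nu)^{\frac12}\ge1,
\]
where $\nu$ may now be small. Fix $x,y$, and let $f=b_\mu(x,\cdot)$ and $g=b_\nu(y,\cdot)$, with supports $\Gamma_1$ and $\Gamma_2$. Then $f=O_{\Gamma_1}(1)$, and $\Gamma_2$ has diameter $O(\e\nu)$. We have to show that
\[
\mathcal K[g]:=\int\psi(t)\langle e^{-itA}g(D)\delta_y,f(D)\delta_x\rangle\,dt=O(R^{-1}).
\]

(i) The range $\nu<1$. Let $\tilde g$ be a bump function on the unit scale which equals $1$ on $\Gamma_2$. Then
\[
g(D)\delta_y=\int\check g(y'-y)\,\tilde g(D)\delta_{y'}\,dy',\qquad|\check g(y')|\lesssim\nu^n\langle\nu y'\rangle^{-n-1}.
\]
For $|y'-y|\le\mu$ we apply Lemma~\ref{nonosc}(b) with $\Gamma=\supp\tilde g$ and $\rho=1$. For the other $y'$ we use the bound $|u|\lesssim1$ from part (a). This gives $|\mathcal K[g]|\lesssim\mu^{-1}+(\mu\nu)^{-1}\lesssim R^{-1}$.

(ii) The range $1\le\nu^2\le R$. Here Lemma~\ref{nonosc}(b) applies with $\Gamma=\Gamma_2$ and $\rho=\nu$. It gives the bound $\nu/\mu=\nu^2R^{-2}\le R^{-1}$.

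(iii) The range $\nu^2>R$. Define $d(t)$ with $\Gamma=\Gamma_2$. If $d(t)\ge\mu$ for all $t\in I$ then Lemma~\ref{nonosc}(a) suffices. If not, \eqref{force} shows that
\begin{equation}\label{axbound}
|\nabla a|\lesssim\mu\qquad\text{on }\{y\}\times\Gamma_2 .
\end{equation}
Set $\rho=R/\nu=\mu/R$, so that $1\le\rho^2\le R$ and $\rho\le\nu$. We decompose $g$ into energy shells,
\[
g=\sum_{l\in\Z}g_l,\qquad g_l=g\,\chi\big(R^{-1}a(y,\cdot)-l\big),
\]
where $\chi\in C_c^\infty(\R)$ and $\sum\chi(\cdot-l)=1$. Fix $l$ and let $\Gamma=\supp g_l$. On the convex hull of $\Gamma_2$ we have $v(y,\cdot)=\nu(\omega+O(\e))$. Hence
\[
O(R)=a(y,\eta)-a(y,\eta')=\nu\,\omega\cdot(\eta-\eta')+O(\e\nu|\eta-\eta'|),\qquad \eta,\eta'\in\Gamma,
\]
and $\Gamma$ satisfies \eqref{flat}. On $\Gamma_2$ the first derivatives of $R^{-1}a(y,\cdot)$ are $O(\rho^{-1})$ and the higher ones are $O(R^{-1})$. Therefore
\begin{equation}\label{gl}
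|\pa^\alpha g_l|\lesssim\rho^{-\min(|\alpha|,2)} .
\end{equation}
We claim that
\begin{equation}\label{claim}
(R^{-1}A-l)^kg_l(D)\delta_y=g_{l,k}(D)\delta_y,\qquad g_{l,k}=O_\Gamma(1),\qquad k=0,1,2 .
\end{equation}

To see this, note that $\Op(c)^*\delta_y=\bar c(y,D)\delta_y$ for any symbol $c$, where $\bar c(y,D)$ is a Fourier multiplier. We apply this to $\Op(c)=\bar G(D)A$, for a Schwartz function $G$. The composition formula gives
\[
(R^{-1}A-l)G(D)\delta_y=\big((\mathcal L+R^{-1}\mathcal R)G\big)(D)\delta_y,
\]
where
\[
\mathcal L=\big(R^{-1}a(y,\eta)-l\big)+iR^{-1}a_x(y,\eta)\cdot\nabla_\eta
\]
and $\mathcal R$ is bounded on $S(M)$ for every order function $M(\eta)$. In particular $\mathcal R$ preserves the class $O_\Gamma(1)$. On $\Gamma$ the first coefficient of $\mathcal L$ is $O(1)$ and its derivatives are $O(\rho^{-1})$. By \eqref{axbound} the second coefficient is $O(\rho)$ there, and its derivatives are $O(R^{-1})$. It follows from \eqref{gl} that $|\pa^\alpha\mathcal Lg_l|\lesssim\rho^{-\min(|\alpha|,1)}$, and then that $|\pa^\alpha\mathcal L^2g_l|\lesssim1$. Both functions are supported in $\Gamma$. Finally, on all of $\R^n$ the coefficients of $\mathcal L$ and their derivatives are $O(\rho\langle\dist(\eta,\Gamma)\rangle^2)$, so $R^{-1}\mathcal L\mathcal R$ preserves $O_\Gamma(1)$ as well. This proves \eqref{claim}.

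Now write $l^2=(R^{-1}A-(R^{-1}A-l))^2$, use $e^{-itA}A=i\pa_te^{-itA}$, and integrate by parts in $t$. Since $R\ge1$, \eqref{claim} and Lemma~\ref{nonosc}(b) give
\[
(1+l^2)|\mathcal K[g_l]|\lesssim\sum_{k=0}^2\int_I|\langle e^{-itA}g_{l,k}(D)\delta_y,f(D)\delta_x\rangle|\,dt\lesssim\frac\rho\mu=\frac1R .
\]
Summation over $l$ completes the proof.
\end{proof}

\section{Weighted $L^p$ eigenfunction bounds}

Let $V$ be a real $C^1$ potential with
\begin{equation}\label{V2}
\|\pa^\alpha V\|_{L^\infty}\le C_V,\qquad|\alpha|=2,
\end{equation}
and let $E\in\R$. We introduce the functions
\[
L=1+|V-E|^{\frac12}+|\nabla V|,\qquad m=|V-E|^{\frac12}+L^{\frac13},
\]
which satisfy $L^{1/3}\le m\le2L$. The size of $L$ is preserved for unit time along trajectories of energy $E$. The function $m$ is the local frequency, truncated at the Airy scale, and $m/L$ is a time scale on which $m$ keeps its size. For dyadic $\la,\mu\ge1$ let
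\[
D_{\la,\mu}=\{\la\le L<2\la,\ \mu\le m<2\mu\},\qquad
\|f\|_{l^2L^{p,2}}^2=\sum_{\la,\mu}\|f\|_{L^{p,2}(D_{\la,\mu})}^2 ,
\]
with the convention that $L^{\infty,2}=L^\infty$. We also set
\[
\sigma=\frac12-\frac1p,\qquad p_c=\frac{2(n+1)}{n-1},\qquad
w_p=\begin{cases}m^\sigma\,(m/L)^{\frac{(n+1)\sigma-1}2}&2\le p\le p_c,\\[2pt] m^{1-n\sigma}&p_c\le p\le\infty .\end{cases}
\]
By $P_{[E,E+1]}$ we denote the spectral projector of $H_V$.

\begin{theorem}\label{main}
Let $n\ge2$ and let $V$ satisfy \eqref{V2}.

a) If $2<p\le p_c$ then for all $\phi$ in the domain of $H_V$
\begin{equation}\label{low}
\|w_p\phi\|_{l^2L^{p,2}}\lesssim\|\phi\|_{L^2}+\|(H_V-E)\phi\|_{L^2}.
\end{equation}

b) If $p_c\le p\le\infty$ then
\begin{equation}\label{high}
\|w_pP_{[E,E+1]}\phi\|_{l^2L^{p,2}}\lesssim\|\phi\|_{L^2}.
\end{equation}
The constants depend only on $n$, $p$ and $C_V$.
\end{theorem}

For $2<p<\infty$ we have $\|f\|_{L^{p,2}}^2\sim\||f|^2\|_{L^{p/2,1}}$, and $L^{p/2,1}$ is a normed space. By the triangle inequality,
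\begin{equation}\label{embed}
l^2L^{p,2}\subset L^{p,2}(\R^n)\subset L^p(\R^n).
\end{equation}
So the theorem contains the global weighted bounds. At $p=p_e$ we have $\sigma=\frac1{n+3}$ and $w_p=L^{1/(n+3)}$, which gives \eqref{special}.

The potentials considered in \cite[Theorems 3 and 4]{KT} satisfy, in addition to \eqref{V2},
\begin{equation}\label{KTclass}
V\sim|x|^2,\qquad|\nabla V|\sim|x| .
\end{equation}
For $E=\la^2\ge1$ we then have $L\sim\la+|x|$. In the regions
\[
D_j^{int}=\{\la^2-V\sim2^{-2j}\la^2\},\qquad1\le2^j\le\la^{\frac23},
\]
of \cite{KT} we have $L\sim\la$ and $m\sim2^{-j}\la$. Hence we obtain:

\begin{cor}\label{cor}
Let $n\ge2$, let $V$ satisfy \eqref{V2} and \eqref{KTclass}, and suppose that $\|\phi\|_{L^2}+\|(H_V-\la^2)\phi\|_{L^2}\le1$. Then $\|\phi\|_{L^{p_e,2}}\lesssim\la^{-\frac1{n+3}}$, and
\begin{align*}
\sum_j\Big(\la^\sigma2^{\frac j2(1-(n+3)\sigma)}\|\phi\|_{L^{p,2}(D_j^{int})}\Big)^2&\lesssim1,\qquad2<p\le p_c,\\
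\sum_j\Big((2^{-j}\la)^{1-n\sigma}\|P_{[\la^2,\la^2+1]}\phi\|_{L^{p,2}(D_j^{int})}\Big)^2&\lesssim1,\qquad p_c\le p\le\infty .
\end{align*}
\end{cor}

In \cite{KT} the supremum of each of these sequences is bounded. The norm $l^\infty_\la L^p$ used there has only two further terms, for the boundary layer and for the exterior. It follows that for $n\ge 2$ and $p>2$, Theorems 3 and 4 of \cite{KT} hold with $l^2_\la L^p$, and hence with $L^p$, in place of $l^\infty_\la L^p$.

\smallskip
{\em The excluded cases.} Neither $p=2$ nor $n=1$ can be allowed. In both cases a single Hermite eigenfunction saturates the bounds in all the regions $D_j^{int}$ at once, see \cite[Sections 3 and 5]{KT}.

\smallskip
We deduce Theorem~\ref{main} from a statement for general symbols, which is used again in the next section. Let $a$ satisfy \eqref{a1} and \eqref{a2}. Define $\zeta(x)$ by $v(x,\zeta(x))=0$, and set
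\[
V(x)=a(x,\zeta(x))=\min_\xi a(x,\xi),\qquad q=a-V .
\]
All derivatives of positive order of $\zeta$ and of $\nabla V=a_x(x,\zeta(x))$ are bounded, and
\begin{equation}\label{q}
|v|\sim|\xi-\zeta(x)|,\qquad q\sim|v|^2,\qquad a_x=\nabla V+O(|v|).
\end{equation}
We define $L$, $m$ and $w_p$ with this $V$ and with $E=0$, and write $\|\phi\|_A=\|\phi\|_{L^2}+\|A\phi\|_{L^2}$.

\begin{prop}\label{local}
Let $n\ge2$, $2<p\le p_c$, and let $a$ satisfy \eqref{a1} and \eqref{a2}. Fix $C\ge1$, and for dyadic $\mu$ let $D_\mu=\{C^{-1}\la\le L\le C\la,\ \mu\le m<2\mu\}$. Then
\[
\sum_\mu\|w_p\phi\|_{L^{p,2}(D_\mu)}^2\lesssim\|\phi\|_A^2,\qquad\phi\in\mathcal S .
\]
\end{prop}

Throughout the proof we use the notation
\[
\tau_\nu=\frac\nu{\nu+\la},\qquad W_\nu=\nu^\sigma\tau_\nu^{\frac{(n+1)\sigma-1}2},\qquad\nu\gtrsim\la^{\frac13}.
\]
In $D_\mu$ we have $\la^{1/3}\lesssim\mu\lesssim\la$, $\mu+|\nabla V|\sim\la$ and $w_p\sim W_\mu$. We call a symbol $b\in S_\nu$ {\em $\nu$-admissible} if
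\[
|v|\lesssim\nu,\qquad\nu+|\nabla V|\sim\nu+\la\qquad\text{on }\supp b .
\]

\begin{proof}[Proof of Proposition~\ref{local}: the $L^2$ bound]
We first show that for $\nu$-admissible $b$ and $2\le p<\infty$
\begin{align}
\|\Op(b)\phi\|_{L^{p,2}}&\lesssim\nu^{n\sigma}\tau_\nu^{\frac12}\|\phi\|_{L^2}^{\frac12}\|\phi\|_A^{\frac12},\label{smooth}\\
\|\Op(ab)\phi\|_{L^{p,2}}&\lesssim\nu^{n\sigma}\tau_\nu^{-\frac12}\|\phi\|_A .\label{ell}
\end{align}
For $p=2$, \eqref{smooth} is a frequency space counterpart of the $L^2$ bounds in \cite{KT}. It reflects the fact that a trajectory spends time $O(\tau_\nu)$ in the support of $b$.

Let $M_\nu=\langle v/\nu\rangle^{-n}$, which is an order function uniformly in $\nu\gtrsim1$. If $c\in S(M_\nu)$ then $\Op(c)$ is bounded in $L^2$, and it maps $L^2$ to $L^\infty$ with norm $O(\nu^{n/2})$. By real interpolation,
\begin{equation}\label{bern}
\|\Op(c)\|_{L^2\to L^{p,2}}\lesssim\nu^{n\sigma},\qquad c\in S(M_\nu).
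\end{equation}
This gives \eqref{smooth} if $\nu\gtrsim\la$.

Suppose now that $\nu\ll\la$. Choose a cutoff $\chi$ which is a smooth function of $\nabla V/\la$ and $v/\la$, equals $1$ on $\supp b$, and is supported where $|\nabla V|\sim\la$ and $|v|\le c\la$, with $c$ a small constant. Put
\[
\theta=-\la^{-1}\nabla V(x)\cdot(\xi-\zeta(x)).
\]
This is an affine function of $\xi$, and on $\supp\chi$ its derivatives of positive order are bounded. By \eqref{q},
\[
\{a,\theta\}=v\cdot\theta_x+\la^{-1}a_x\cdot\nabla V=\la^{-1}|\nabla V|^2+O(|v|)\sim\la\qquad\text{on }\supp\chi .
\]
By \eqref{a2} the functions $v/\la$, $a_x/\la$ and $\theta_x$ obey the $S_\la$ bounds on $\supp\chi$. Therefore
\[
G=\chi^2\arctan(\theta/\nu)\in S(1),\qquad e=\chi\,(\la^{-1}\{a,\theta\})^{\frac12}\langle\theta/\nu\rangle^{-1}\in S_\nu ,
\]
and $\{a,G\}-\la\nu^{-1}e^2\in S(1)$. In the $L^2$ operator norm we have
\[
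i[A,G^w]=\{a,G\}^w+O(1),\qquad(e^2)^w=(e^w)^2+O(\nu^{-2}).
\]
Since $\nu^3\gtrsim\la$, it follows that
\[
\la\nu^{-1}\|e^w\phi\|_{L^2}^2\lesssim|\langle[A,G^w]\phi,\phi\rangle|+\|\phi\|_{L^2}^2\lesssim\|\phi\|_{L^2}\|\phi\|_A .
\]
On $\supp b$ we have $e\sim1$. Thus $b/e\in S_\nu\cap S(M_\nu)$ and
\[
\Op(b)-\Op(b/e)e^w\in\nu^{-1}\Op S(M_\nu).
\]
Now \eqref{smooth} follows from \eqref{bern}, because $\nu^{-1}\lesssim\tau_\nu^{1/2}$.

For \eqref{ell} we use
\[
\Op(ab)-\Op(b)A-i\Op(b_\xi\cdot a_x)\in\Op S(M_\nu).
\]
If $\nu\le\la$ then the symbol $\tau_\nu b_\xi\cdot a_x$ is $\nu$-admissible. If $\nu>\la$ then it belongs to $S(M_\nu)$, and $\tau_\nu\sim1$. So \eqref{ell} is a consequence of \eqref{smooth} and \eqref{bern}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}: the sum over frequencies]
Let $\chi_0$ be a smooth real function on $\R^n$ which equals $1$ in the unit ball and is supported in the ball of radius $2$. Given a real $\kappa\in C_c^\infty(0,\infty)$, we set
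\[
\kappa_\nu(x)=\kappa\Big(\frac{\nu^2+|\nabla V|^2}{\nu^2+\la^2}\Big),\qquad s_\nu^0=\kappa_\nu\,\chi_0(v/\nu),\qquad s_\nu=\kappa_\nu\,\big(\chi_0(v/\nu)-\chi_0(2v/\nu)\big).
\]
By \eqref{a2}, $s_\nu$ is $\nu$-admissible, and so is $s^0_\nu$ when $\nu\lesssim\la$. We shall prove that
\begin{equation}\label{freq}
\sum_{\la^{1/3}\lesssim\mu\lesssim\la}W_\mu^2\|\Op(s_\mu)\phi\|_{L^{p,2}}^2\lesssim\|\phi\|_A^2,\qquad2<p\le p_c ,
\end{equation}
where $\mu$ is dyadic.

By a finite partition of unity in $v/\mu$ we may replace $\Op(s_\mu)$ with $B_\mu=\Op(b_\mu)$, where $b_\mu=s_\mu\chi_1(v/\mu)$. Here $\chi_1$ is independent of $\mu$ and is supported in a ball $B(\omega,\e)$ as in Theorem~\ref{disp}. Note that $\nabla b_\mu\in S(\mu^{-1})$.

Choose $\vartheta\in C_c^\infty(-t_0/32,t_0/32)$ with $\hat\vartheta\ge0$, and $\hat\vartheta\ge1$ on $[0,1]$. Let
\[
\Pi=\hat\vartheta(A)=\int\vartheta(t)e^{-itA}dt=\sum_{T\le1/8}\Pi_T ,
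\]
where $T$ is dyadic. It suffices to show that for some $c>0$
\begin{equation}\label{offdiag}
W_\mu W_\nu\|B_\mu\Pi B_\nu^*\|_{L^{p',2}\to L^{p,2}}\lesssim(\nu/\mu)^c,\qquad\nu\le\mu .
\end{equation}
Indeed, Schur's test and the $TT^*$ argument then bound the map $\phi\mapsto(W_\mu B_\mu\Pi^{1/2}\phi)_\mu$ from $L^2$ to $l^2(L^{p,2})$. The same bound follows with $1_{[0,1)}(A)$ in place of $\Pi^{1/2}$. Replacing $a$ by $a-k$ affects neither the hypotheses nor the symbols $b_\mu$, so it holds for $1_{[k,k+1)}(A)$ uniformly in $k\in\Z$. This gives \eqref{freq}, since $\sum_k\|1_{[k,k+1)}(A)\phi\|_{L^2}\lesssim\|\phi\|_A$.

We need two $L^2$ estimates to go with Theorem~\ref{disp}. From \eqref{smooth} with $p=2$ we get
\[
\|B_\mu\langle TA\rangle^{-1}\|_{L^2\to L^2}\lesssim\min(1,\tau_\mu/T)^{\frac12}.
\]
As $\Pi_T=T\hat\psi(TA)$, this yields
\begin{equation}\label{l2a}
\|B_\mu\Pi_TB_\nu^*\|_{L^2\to L^2}\lesssim\min(T,\tau_\mu)^{\frac12}\min(T,\tau_\nu)^{\frac12}.
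\end{equation}
Next, $\{a,b_\mu\}\in S(\la/\mu)$, so $[A,B_\mu]=O(\tau_\mu^{-1})$ and $[e^{-itA},B_\mu]=O(|t|/\tau_\mu)$. If $\nu\le\mu/8$ then $b_\mu b_\nu=0$, and hence $B_\mu B_\nu^*=O(\nu^{-1})$. Together with \eqref{l2a} this gives
\begin{equation}\label{l2b}
\|B_\mu\Pi_TB_\nu^*\|_{L^2\to L^2}\lesssim T\min\Big(\frac T{\tau_\mu}+\frac1\nu,\Big(\frac{\tau_\nu}T\Big)^{\frac12}\Big)\lesssim T\Big(\frac\nu\mu\Big)^{\frac13}.
\end{equation}
In the last step we used $\nu\gtrsim\la^{1/3}\gtrsim\mu^{1/3}$. The resulting bound is trivially true also for $\mu/8<\nu\le\mu$.

{\bf a) The case $2<p<p_c$.} Real interpolation between \eqref{dispest} and \eqref{l2a} gives
\[
W_\mu W_\nu\|B_\mu\Pi_TB_\nu^*\|_{L^{p',2}\to L^{p,2}}\lesssim F(T/\tau_\mu)F(T/\tau_\nu),\qquad F(s)=\min\big(s^{\frac{1-(n+1)\sigma}2},s^{-\frac{(n-1)\sigma}2}\big).
\]
Since $n\ge2$ and $0<\sigma<\frac1{n+1}$, the function $F$ has power decay both at $0$ and at $\infty$. As $\tau_\nu/\tau_\mu\sim\nu/\mu$, summation in $T$ gives \eqref{offdiag}.

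{\bf b) The case $p=p_c$.} Now $\sigma=\frac1{n+1}$ and $W_\mu=\mu^\sigma$. We sum in $T$ by the method of Keel and Tao \cite{KeelTao}; compare the Lorentz space form of the Stein--Tomas theorem due to Bak and Seeger \cite{BS}. With $\sigma_i=\frac12-\frac1{p_i}$, consider the estimate
\begin{equation}\label{two}
\mu^{\sigma_1}\nu^{\sigma_2}\|B_\mu\Pi_TB_\nu^*\|_{L^{p_2'}\to L^{p_1}}\lesssim T^{1-\frac{n+1}2(\sigma_1+\sigma_2)}.
\end{equation}
By \eqref{dispest} and the trivial $L^2$ bound, it holds for $0\le\sigma_1=\sigma_2\le\frac12$. Fix $p_0\in(2,p_c)$. The operator $\Pi_T\Pi_T^*$ has the form $T\sum_{T'\le8T}\Pi_{T'}$, with $T'$ dyadic. Hence
\[
\mu^{2\sigma_0}\|B_\mu\Pi_T\|_{L^2\to L^{p_0}}^2\lesssim T\sum_{T'\le8T}(T')^{1-(n+1)\sigma_0}\lesssim T^{2-(n+1)\sigma_0}.
\]
So \eqref{two} holds at $(\sigma_1,\sigma_2)=(\sigma_0,0)$ and, by duality, at $(0,\sigma_0)$. At $(0,0)$ we have the improved bound \eqref{l2b}. The point $(\sigma,\sigma)$ is interior to the convex hull of these three points and $(\frac12,\frac12)$. By interpolation, \eqref{two} holds in a neighborhood of $(\sigma,\sigma)$ with an additional factor $(\nu/\mu)^c$ on the right.

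Let $f,g\in L^{p',2}$ have norm one. Using their decreasing rearrangements we write $f=\sum_{j\in\Z}\alpha_jf_j$ and $g=\sum_{k\in\Z}\beta_kg_k$, with $\|\alpha\|_{l^2}+\|\beta\|_{l^2}\lesssim1$. Here $f_j$ is supported in a set of measure at most $2^j\mu$ and is bounded by $(2^j\mu)^{-1/p'}$, and likewise for $g_k$ with $2^k\nu$. Then
\[
\|f_j\|_{L^{p_1'}}\le(2^j\mu)^{\sigma_1-\sigma},\qquad\|g_k\|_{L^{p_2'}}\le(2^k\nu)^{\sigma_2-\sigma}.
\]
With $i_T=\frac{n+1}2\log_2T$ we obtain
\[
(\mu\nu)^\sigma|\langle B_\mu\Pi_TB_\nu^*g_k,f_j\rangle|\lesssim(\nu/\mu)^c\,2^{(j-i_T)(\sigma_1-\sigma)+(k-i_T)(\sigma_2-\sigma)}.
\]
We take $\sigma_1-\sigma$ and $\sigma_2-\sigma$ equal to $\pm c'$, with $c'$ small and with the favorable signs. By the Cauchy--Schwarz and Young inequalities,
\[
(\mu\nu)^\sigma|\langle B_\mu\Pi B_\nu^*g,f\rangle|\lesssim\Big(\frac\nu\mu\Big)^c\sum_{T,j,k}|\alpha_j||\beta_k|2^{-c'|j-i_T|-c'|k-i_T|}\lesssim\Big(\frac\nu\mu\Big)^c .
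\]
This proves \eqref{offdiag}, and with it \eqref{freq}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}: the elliptic regions]
Let $K$ be a large dyadic constant. Choose $\kappa$ so that $\kappa_\nu=1$ in $D_\mu$ whenever $\nu\ge\mu/K$. Then
\[
\phi=\Op(s^0_{\mu/K})\phi+\sum_{\mu/K<\nu<K\mu}\Op(s_\nu)\phi+\sum_{\nu\ge K\mu}\Op(s_\nu)\phi\qquad\text{in }D_\mu .
\]
The middle term is controlled by \eqref{freq}. We claim that the other two have $L^{p,2}(D_\mu)$ norm
\begin{equation}\label{err}
O\big(\mu^{n\sigma-2}\tau_\mu^{-\frac12}\|\phi\|_A\big).
\end{equation}
This is enough. Indeed, $\mu^2\tau_\mu\gtrsim1$ implies $W_\mu\lesssim\mu^{1-n\sigma}$. After multiplication by $W_\mu$, the quantity \eqref{err} becomes $O((\la/\mu^3)^{1/2}\|\phi\|_A)$, which is summable over $\mu\gtrsim\la^{1/3}$.

By \eqref{a2} and \eqref{q}, the function $q/\nu^2$ obeys the $S_\nu$ bounds on $\supp s_\nu$, where it is comparable to $1$. If $\nu\lesssim\la$ then it also obeys these bounds on $\supp s_\nu^0$. Hence the symbols $(\nu^2/q)^{k+1}s_\nu$ and $(q/\nu^2)^ks^0_\nu$ are $\nu$-admissible, with each seminorm $O(C_1^k)$. The constant $C_1$ depends only on the constants in the relation $q\sim|v|^2$, and we choose $K^2\ge8C_1$.

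If $\nu\ge K\mu$ and $x\in D_\mu$ then $|V|\le4K^{-2}\nu^2$, and
\[
s_\nu=\nu^{-2}\sum_{k\ge0}\Big(-\frac V{\nu^2}\Big)^k\,a\,\Big(\frac{\nu^2}q\Big)^{k+1}s_\nu .
\]
Functions of $x$ factor out of the left quantization. Applying \eqref{ell} to each term we get
\[
\|\Op(s_\nu)\phi\|_{L^{p,2}(D_\mu)}\lesssim\nu^{n\sigma-2}\tau_\nu^{-\frac12}\|\phi\|_A .
\]
Since $n\sigma<1$, the sum over $\nu\ge K\mu$ satisfies \eqref{err}.

Finally let $\nu=\mu/K$. If $\mu\le2(C\la)^{1/3}$ then $\mu^2\tau_\mu\sim1$, and \eqref{smooth} gives \eqref{err} for $\Op(s^0_\nu)\phi$. Otherwise $|V|\ge\mu^2/4=K^2\nu^2/4$ in $D_\mu$. There we have
\[
s_\nu^0=\frac1V\sum_{k\ge0}\Big(-\frac{\nu^2}V\Big)^k\,a\,\Big(\frac q{\nu^2}\Big)^ks_\nu^0 ,
\]
and \eqref{err} again follows from \eqref{ell}. This completes the proof of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}: the range $p\le p_c$]
We may take $E=0$. Convolution with an even bump function of integral one changes $V$ and $\nabla V$ by $O(1)$, and hence changes $L$ and $m$ by bounded factors. So, as in \cite{KT}, we may assume that all derivatives of $V$ of order at least two are bounded. Then $a=\xi^2+V$ satisfies \eqref{a1} and \eqref{a2} for all $\la$. By density we may take $\phi\in\mathcal S$.

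The function $\tilde L=(1+V^2+|\nabla V|^4)^{1/4}$ is comparable to $L$ and has bounded first and second derivatives. We pair $H_V\phi$ with $\tilde L^{-2}\phi$ and integrate by parts. Since $|V|\le\tilde L^2$, this gives
\[
\|\tilde L^{-1}\nabla\phi\|_{L^2}\lesssim\|\phi\|_A .
\]
Let $\phi_\la=\chi(\tilde L/\la)\phi$, with $\chi\in C_c^\infty(0,\infty)$ chosen so that $\phi_\la=\phi$ where $\la\le L<2\la$. These functions have boundedly overlapping supports, and
\[
|H_V\phi_\la|\lesssim|H_V\phi|+\tilde L^{-1}|\nabla\phi|+|\phi| .
\]
Therefore $\sum_\la\|\phi_\la\|_A^2\lesssim\|\phi\|_A^2$. We obtain \eqref{low} by applying Proposition~\ref{local} to each $\phi_\la$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}: the range $p\ge p_c$]
Here we use the elliptic iteration from \cite{KT}. Take $E=0$ and let $\phi_k=H_V^kP_{[0,1]}\phi$. By part (a),
\[
\|w_{p_c}\phi_k\|_{l^2L^{p_c,2}}\lesssim\|\phi\|_{L^2},\qquad k\ge0 .
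\]
Let $x_0\in D_{\la,\mu}$ and $B=B(x_0,\mu^{-1})$. In $B$ we have $|V-V(x_0)|\lesssim\la/\mu\lesssim\la^{2/3}$, so $L\sim\la$ and $m\sim\mu$ there. When $B$ is rescaled to the unit ball, the equations $-\Delta\phi_k=-V\phi_k+\phi_{k+1}$ have bounded coefficients. Each application of interior elliptic regularity lowers the reciprocal of the Lebesgue exponent by up to $1/n$. After at most $n$ steps we arrive at
\[
|\phi_0(x_0)|\lesssim\mu^{\frac n{p_c}}\sum_{k=0}^n\|\phi_k\|_{L^{p_c}(B)} .
\]
Since $w_\infty m^{n/p_c}=w_{p_c}$, this proves \eqref{high} for $p=\infty$. The remaining cases follow from the inequality
\[
\|f\|_{L^{p,2}}\lesssim\|f\|_{L^{p_c}}^{p_c/p}\|f\|_{L^\infty}^{1-p_c/p},\qquad p_c<p<\infty,
\]
applied in each $D_{\la,\mu}$, and H\"older's inequality for the sum.
\end{proof}

\section{Extensions}

Proposition~\ref{local} also applies to operators with variable coefficients. We state the consequences at the exponent $p_e$. There the estimate of \cite{KTZ}, for smooth coefficients, is in $L^{p_e}$ and has the additional factor $(\log\frac1h)^{1/p_e}$.

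\begin{theorem}\label{semi}
Let $n\ge2$ and $0<h\le1$.

a) Let $X$ be a smooth compact $n$-dimensional manifold without boundary, with a Riemannian metric $g$ of class $C^{1,1}$. Let $V\in C^{1,1}(X)$ be real, with $dV\ne0$ on $\{V=0\}$. Then
\[
\|u\|_{L^{p_e,2}(X)}\lesssim h^{-\frac{n-1}{2(n+3)}}\big(\|u\|_{L^2}+h^{-1}\|(-h^2\Delta_g+V)u\|_{L^2}\big).
\]

b) Let $\mathfrak p\in S(M)$ be a real symbol on $\R^{2n}$, independent of $h$. Suppose that at a point $z_0$ we have $\mathfrak p=0$, $d\mathfrak p\ne0$ and $\pa_\xi^2\mathfrak p>0$. If $\chi\in C_c^\infty(\R^{2n})$ is supported close enough to $z_0$, then
\[
\|\chi(x,hD)u\|_{L^{p_e,2}}\lesssim h^{-\frac{n-1}{2(n+3)}}\big(\|u\|_{L^2}+h^{-1}\|\mathfrak p^w(x,hD)u\|_{L^2}\big).
\]
\end{theorem}

\begin{proof}
We normalize the expression in parentheses to be $1$, and set $\la=h^{-1/2}$ and $\sigma=\frac1{n+3}$. The unitary rescaling $\phi(x)=\la^{-n/2}u(x/\la)$ turns the desired bound into
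\begin{equation}\label{goal}
\|\phi\|_{L^{p_e,2}}\lesssim\la^{-\sigma}.
\end{equation}

a) We may take $u$ smooth. Elliptic regularity gives $\|(h\nabla)^ku\|_{L^2}\lesssim1$ for $k\le2$. So we can use a partition of unity and assume that $u$ is supported in a small coordinate ball, in which the matrix $(g^{jk})$ is close to the identity. We extend the coefficients to $\R^n$ so that $g^{jk}-\delta^{jk}$ and $V$ are compactly supported $C^{1,1}$ functions, the former being uniformly small.

Let $G^{jk}$ and $U$ be the convolutions of $g^{jk}(x/\la)$ and $\la^2V(x/\la)$ with an even bump function of integral one. This changes the coefficients by $O(\la^{-2})$ and $O(1)$, respectively, and
\[
|\pa^\alpha G|+\la^{-2}|\pa^\alpha U|\lesssim\la^{-\min(|\alpha|,2)} .
\]
Since $\|\nabla^k\phi\|_{L^2}\lesssim\la^k$ for $k\le2$, the operator $A_0=G^{jk}D_jD_k+U$ satisfies $\|A_0\phi\|_{L^2}\lesssim1$.

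Let $\phi_0=\chi_0(D/K\la)\phi$ and $\phi_1=\phi-\phi_0$, with $K$ large. The commutators of this multiplier with $G^{jk}$ and $U$ have norms $O(\la^{-2})$ and $O(1)$. Hence $A_0\phi_0$ and $A_0\phi_1$ are bounded in $L^2$. At frequencies $|\xi|\ge K\la$ the operator $A_0$ is a small perturbation of $-\Delta$, so $\|\Delta\phi_1\|_{L^2}\lesssim1$. By Bernstein's inequality,
\[
\|\phi_1\|_{L^{p_e,2}}\lesssim\la^{n\sigma-2}\le\la^{-\sigma}.
\]
For $\phi_0$ we have $A_0\phi_0=\Op(a)\phi_0$, where
\[
a=\xi^2+U+\chi_0(\xi/2K\la)(G^{jk}-\delta^{jk})\xi_j\xi_k .
\]
This symbol satisfies \eqref{a1} and \eqref{a2}, and $\min_\xi a=U$. The hypothesis on $V$ implies that $L\sim\la$ on $\supp\phi$. Proposition~\ref{local} and \eqref{embed} bound the $L^{p_e,2}$ norm of $\phi_0$ on this set by $O(\la^{-\sigma})$, and \eqref{goal} follows.

b) Let $\mathfrak p_2$ be the second order Taylor polynomial of $\mathfrak p$ at $z_0=(x_0,\xi_0)$, and set
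\[
\tilde{\mathfrak p}(z)=\mathfrak p_2(z)+\tilde\chi((z-z_0)/r)\,(\mathfrak p-\mathfrak p_2)(z),
\]
where $\tilde\chi\in C_c^\infty(\R^{2n})$ equals $1$ near the origin. For small fixed $r$ we have $\pa_\xi^2\tilde{\mathfrak p}=\pa_\xi^2\mathfrak p(z_0)+O(r)>0$. As $\tilde{\mathfrak p}$ is quadratic outside a compact set, the symbol $a(z)=\la^2\tilde{\mathfrak p}(z/\la)$ satisfies \eqref{a1} and \eqref{a2}. If $\tilde{\mathfrak p}=\mathfrak p$ near $\supp\chi$, then
\[
\tilde{\mathfrak p}^w(x,hD)\chi(x,hD)=\chi(x,hD)\mathfrak p^w(x,hD)+O_{L^2\to L^2}(h).
\]
So if $\phi$ is the rescaling of $\chi(x,hD)u$, then $\|\phi\|_A\lesssim1$. The function $\min_\xi\tilde{\mathfrak p}$ and its gradient cannot both vanish at $x_0$, since this would force $d\mathfrak p(z_0)=0$. Therefore $L\sim\la$ on $\supp\phi$ when $\supp\chi$ is small enough, and \eqref{goal} follows from Proposition~\ref{local} and \eqref{embed}.
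\end{proof}

\section{Remarks on optimality}

\subsection{The summation exponent}
Consider the Hermite operator and a large eigenvalue $E=\la^2$. We show that square summability is the only restriction on how large an eigenfunction can be in the different regions $D_j^{int}$.

We use the examples in \cite[Sections 5.3 and 5.4]{KT}. For $1\ll2^j\ll\la^{2/3}$ they provide a normalized eigenfunction $\phi_j$ and a set $Q_j\subset D_j^{int}$ such that
\[
|Q_j|\sim\la2^{-\frac{n+3}2j},\qquad|\phi_j|\gtrsim\la^{-\frac12}2^{\frac{n+1}4j}\ \text{ in }Q_j ,
\]
and a second such pair with
\[
|Q_j|\sim(2^{-j}\la)^{-n},\qquad|\phi_j|\gtrsim(2^{-j}\la)^{\frac{n-2}2}\ \text{ in }Q_j .
\]
We take the first pair if $p\le p_c$ and the second if $p>p_c$. In both cases $w_p|\phi_j|\gtrsim|Q_j|^{-1/p}$ in $Q_j$.

\begin{prop}
Let $n\ge2$ and $2<p\le\infty$. Let $c_j\ge0$, for $1\ll2^j\ll\la^{2/3}$, satisfy $\sum c_j^2=1$. Then there is a normalized eigenfunction $\phi$ of $H$ with eigenvalue $\la^2$ such that
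\[
\|w_p\phi\|_{L^p(D_j^{int})}\gtrsim c_j\qquad\text{for all }j .
\]
If $p<\infty$ then also $\|w_p\phi\|_{L^{p,r}}\gtrsim\|c\|_{l^r}$ for $1\le r\le\infty$.
\end{prop}

\begin{proof}
On the eigenspace consider the linear functionals
\[
\ell_j(\phi)=|Q_j|^{-\frac1{p'}}\int_{Q_j}w_p\,\phi\,\frac{\bar\phi_j}{|\phi_j|}\,dx .
\]
Testing with $\phi_j$ shows that $\|\ell_j\|\gtrsim1$. Ball's complex plank theorem \cite{Ball} states that for finitely many unit vectors $e_j$ in a complex Hilbert space, and $\sum c_j^2=1$, there is a unit vector $\phi$ with $|\langle\phi,e_j\rangle|\ge c_j$ for all $j$. Hence there is a normalized eigenfunction with
\[
\int_{Q_j}|w_p\phi|\,dx\gtrsim c_j|Q_j|^{\frac1{p'}}\qquad\text{for all }j .
\]
The first claim follows from H\"older's inequality. For the second, let $f^{**}(s)$ be the average over $[0,s]$ of the decreasing rearrangement of $f=w_p\phi$. Then $s^{1/p}f^{**}(s)\gtrsim c_j$ for $s\sim|Q_j|$. The measures $|Q_j|$ are comparable to a geometric sequence, so
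\[
\|f\|_{L^{p,r}}\sim\|s^{\frac1p}f^{**}\|_{L^r(ds/s)}\gtrsim\|c\|_{l^r}. \qedhere
\]
\end{proof}

Taking all the $c_j$ equal, we see that for $1\le r<2$ the estimates with $l^rL^p$ or $L^{p,r}(\R^n)$ on the left fail by a factor $(\log\la)^{\frac1r-\frac12}$.

\subsection{The weights}
In the allowed region the weight $w_p$ is sharp for each individual potential. Let $V$ satisfy \eqref{V2}, and let $x_0$ be a point with $V(x_0)<E$. Put
\[
\la=L(x_0),\qquad\mu=m(x_0),\qquad\tau=\mu/\la,\qquad r=\mu\tau .
\]
We assume that $x_0$ lies outside the Airy layer, that is, $\mu^3\gg\la$. In the ball $B=B(x_0,cr)$, with $c$ small, we then have $E-V\sim\mu^2$, $L\sim\la$ and $m\sim\mu$. This remains true if $E$ is changed by at most $c\mu^2$.

\begin{prop}
For $2\le p\le\infty$ there is $E'$ with $|E'-E|\le c\mu^2$ such that
\[
\|P_{[E',E'+1]}\|_{L^2\to L^p(B)}\gtrsim w_p(x_0)^{-1}.
\]
\end{prop}

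\begin{proof}
Suppose that $u\neq0$ is supported in $Q\subset B$ and that $\|(H_V-E)u\|_{L^2}\le\Lambda\|u\|_{L^2}$, with $\Lambda\ge1$. At least three quarters of the spectral measure of $u$ lies in $[E-2\Lambda,E+2\Lambda]$. So for some $E'$ in this interval
\[
\|P_{[E',E'+1]}u\|_{L^2}\gtrsim\Lambda^{-\frac12}\|u\|_{L^2}\ge\Lambda^{-\frac12}|Q|^{-\sigma}\|u\|_{L^{p'}} .
\]
By duality, the norm in the statement is at least a multiple of $\Lambda^{-1/2}|Q|^{-\sigma}$.

For $p\ge p_c$ we take $u=e^{ix\cdot\xi_0}\chi_0(\mu(x-x_0)/K)$, where $|\xi_0|^2=E-V(x_0)$ and $K$ is large. Then $|Q|\sim(K/\mu)^n$, and we can take $\Lambda\sim\mu^2/K+K\la/\mu\ll\mu^2$. This gives the lower bound $\mu^{n\sigma-1}$.

For $p\le p_c$ we use a tube around a classical path $\gamma$ of energy $E$, parametrized by arclength, with $\gamma(0)=x_0$. Let $k(s)=(E-V(\gamma(s)))^{1/2}$. Newton's law says that $-2k^2\gamma''$ is the component of $\nabla V$ normal to $\gamma$. Hence $\gamma''=O(r^{-1})$, $\gamma'''=O(r^{-2})$ and $k'=O(\mu/r)$. Write points near $\gamma$ as $x=\gamma(s)+y$ with $y\perp\gamma'(s)$, so that $\nabla s=(1-\gamma''\cdot y)^{-1}\gamma'$. The phase $\Theta=\int_0^sk$ satisfies
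\[
|\nabla\Theta|^2+V-E=O(\tau^{-2}|y|^2),\qquad\Delta\Theta=O(\tau^{-1}),\qquad\nabla\Theta\cdot\nabla|y|^2=0 ,
\]
because the terms linear in $y$ cancel in the first expression. Note that $\tau^{1/2}\ll r$. With $\chi\in C_c^\infty(-c/2,c/2)$ and $\chi(0)=1$, we set
\[
u=e^{i\Theta}\chi(s/r)\chi(|y|^2/\tau).
\]
Then we can take $\Lambda\sim\tau^{-1}\ll\mu^2$ and $|Q|\sim\mu\tau^{\frac{n+1}2}$, and so $\Lambda^{-1/2}|Q|^{-\sigma}\sim w_p(x_0)^{-1}$.
\end{proof}

We make no claim of optimality in the forbidden region $\{V>E\}$, where ellipticity gives additional decay as in \cite{KT}.

\end{document}
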